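\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\IS{\mathbb{S}}
\def\IP{\mathbb{P}}
\def\Oh{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\e{\varepsilon}
\def\Det{\mathsf{Detector}}
\def\Crit{\mathsf{Crit}}
\def\Sweep{\mathsf{Sweep}}
\newcommand{\out}[1]{\langle #1\rangle}
\newcommand{\linea}{\par\vspace{3pt}\hrule\vspace{5pt}}

\title{\bf Computing the Low-Degree Homology of\\ Semialgebraic Sets in Nearly Optimal Time}
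\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small
{\bf Abstract.}
For every fixed $\ell$ we give a randomized algorithm that computes the
homology groups $H_0,\ldots,H_\ell$ (Betti numbers and torsion
coefficients) of any semialgebraic subset of $\R^n$ defined by $s$
polynomials of degree at most $d$. Its cost is
$(sd)^{n(\log n)^{\Oh(1)}}$ on every input, with no dependence on a
condition number. The exponent is optimal up to the logarithmic factor;
the previous one was $n^{\Oh(\ell)}$. The algorithm applies to real
projective sets, singular or not. It rests on a theorem of Lefschetz type:
the groups in question are determined by the intersections of the set with
two algebraic sets of polylogarithmic dimension and nearly optimal degree.

{\bf AMS classification numbers:} 14P10, 14Q20, 68W30, 55N30.
}\end{quote}

\section{Introduction}

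The subject of this paper is the worst-case cost of computing a homology
group of a real algebraic or semialgebraic set.

Consider a subset of $\R^n$ defined by $s$ polynomials of degree at most
$d$. Its Betti numbers are bounded by $(sd)^{\Oh(n)}$, and one can decide
whether it is empty with $(sd)^{\Oh(n)}$ operations~\cite{BPR}. An
exponent linear in $n$ is therefore the benchmark for algorithms in this
area. Cylindrical decomposition~\cite{Collins} yields all the homology
groups, but its exponent is $2^{\Oh(n)}$.

Cucker, Krick and Shub~\cite{CKS} approached the problem numerically. They
compute all the homology groups of the projective zero set of a system $f$
of degree $D$ with cost $(nD\kappa(f))^{\Oh(n^2)}$, where $\kappa(f)$ is a
condition number. This is $(nD)^{\Oh(n^3)}$ for most systems. Their method
was later extended to semialgebraic sets~\cite{BCL,BCT}. It gives no bound
in the worst case, because $\kappa(f)$ is unbounded, and is infinite for
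singular sets.

Singly exponential worst-case bounds are available in low degrees. Basu,
Pollack and Roy~\cite{BPR08} obtained one for the first Betti number.
Basu~\cite{Basu} computes the first $\ell$ Betti numbers with cost
$(sd)^{n^{\Oh(\ell)}}$, and Basu and Karisani~\cite{BK} compute, with the
same cost, a simplicial complex with the correct homotopy type up to
degree $\ell$.

The benchmark has been approached in degree zero, where the task is to
count connected components. Roadmaps, introduced by Canny~\cite{Canny}, do
this for semialgebraic sets with exponent $\Oh(n^2)$, see~\cite{BPR00}.
For algebraic sets the exponent was lowered to $\Oh(n^{3/2})$
in~\cite{SS11,BRSS}, and then to $n(\log n)^{\Oh(1)}$ by Basu and
Roy~\cite{BR}. A sharper bound of the latter kind holds for smooth sets,
through the randomized algorithms of Safey El Din and Schost~\cite{SS17}
and of~\cite{PSS}.

We show that a nearly linear exponent can be reached in every fixed
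degree, with integer coefficients, and for all semialgebraic sets.
\medskip

Some conventions are needed for the statement.

The input is a set $S\subset\R^n$ defined by a Boolean combination of sign
conditions on $s\ge1$ real polynomials of degree at most $d$, where
$d\ge2$. We assume that the Boolean formula has length $(sd)^{\Oh(n)}$.
Every such set has a formula of this length, and a longer formula only
multiplies the cost by its length. The {\em cost} is the number of
arithmetic operations and comparisons of real numbers, as
in~\cite{BSS,CKS}. Drawing a number uniformly from $[0,1]$ counts as one
operation. The integer $\ell\geq0$ is fixed throughout, and the constants
in the $\Oh$ notation may depend on it. We write $\log x$ for
$\max\{1,\log_2x\}$. For a system $f$ of at most $n$ homogeneous
polynomials in $n+1$ variables, of degrees at most $D$ with $D\ge2$, we
denote by $\cM_\IS\subset\IS^n$ and $\cM_\IP\subset\IP^n(\R)$ its zero
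sets.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $S$, returns the Betti numbers
and torsion coefficients of $S$ in all degrees $j\le\ell$ and $j\ge
n-\ell$. It has the following properties.
\begin{description}
\item[(i)] On every input its cost is bounded by
$$
   (sd)^{\Oh(n\log^{4\ell+6}n)}
$$
and its output is correct with probability one.
\item[(ii)] It yields the groups $H_j(\cM_\IS)$ and $H_j(\cM_\IP)$, for
$j\le\ell$, with cost $D^{\Oh(n\log^{4\ell+6}n)}$. This holds for all
systems $f$, including those with $\kappa(f)=\infty$.
\item[(iii)] If the coefficients are integers of at most $L$ bits, it can
be run on a probabilistic Turing machine in time
$L^{\Oh(1)}(sd)^{\Oh(n\log^{4\ell+6}n)}$, with probability of error at
most $2^{-n}$.
\end{description}
\end{theorem}

Parts~(i) and~(ii) are proved in Section~\ref{sec:betti} and part~(iii) in
Section~\ref{sec:bit}.

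\begin{remark}
When $d\ge n^2$ one polynomial has $\binom{n+d}{n}\ge d^{n/2}$
coefficients. So, for a single equation of such a degree, our cost is the
size of the input raised to the power $(\log n)^{\Oh(1)}$, and the exponent
in~(i) is optimal up to this factor. The theorem does not cover the
degrees between $\ell$ and $n-\ell$, for which we have not been able to
obtain a nearly linear exponent. Also, the algorithm uses exact
arithmetic, and we make no claim about numerical stability.
\end{remark}

The geometric fact behind the algorithm is the following. By the degree of
a complex algebraic set we mean the sum of the degrees of its irreducible
components.

\begin{theorem}\label{thm:lefschetz}
Assume that $S$ is bounded and is defined by weak inequalities, without
negations. There are algebraic sets $Z\subset Z'\subset\C^n$ of dimension
$\Oh(\log^{\ell+1}n)$ and degree $(nsd)^{\Oh(n\log^{2\ell+2}n)}$ such
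that, for all $j\le\ell$ and all abelian groups $\Lambda$, restriction
induces an isomorphism
$$
  H^j(S;\Lambda)\;\cong\;
  {\rm Im}\big(H^j(S\cap Z';\Lambda)\to H^j(S\cap Z;\Lambda)\big).
$$
\end{theorem}

For a smooth complex projective variety a generic linear section of
dimension $\ell+1$ plays this role. Linear sections cannot do so over the
reals, where they may even miss $S$. Basu and Percival~\cite{BP} proposed
to compute homology through low-dimensional subsets of $S$. They
constructed curves carrying $H_1(S)$, with exponent $\Oh(n^2)$, and
conjectured that $H_\ell(S)$ is carried by $\ell$-dimensional subsets with
exponent $\Oh(n^{\ell+1})$. Theorem~\ref{thm:lefschetz} allows a larger
dimension and achieves a much smaller exponent.

From the roadmap algorithms of~\cite{SS11,BR,SS17} we take the idea of
halving the dimension by passing to a polar variety and to some fibers of
a projection. Two things make this idea work in higher degrees. First, we
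apply it to complexes of sheaves. The discrepancy between a complex and
its restriction to the polar variety is a new complex, and the fibers
needed in degree $i$ are found by solving the problem for the new complex
in degree $i-1$. Second, we make no attempt to keep the dimension minimal.
Every auxiliary parameter becomes a free variable, so that the recursion
involves no stratifications, and the algebraic sets are given by explicit
monic equations.

Section~\ref{sec:basics} collects the tools. Section~\ref{sec:algorithm}
contains the recursive construction, and Section~\ref{sec:betti} derives
the homology groups from it. Three results stated without proof in
Section~\ref{sec:basics} are proved in Section~\ref{sec:proofs}.
Section~\ref{sec:bit} treats integer data.

\section{The main ingredients}\label{sec:basics}

\subsection{Complexes and detecting sets}

By a {\em complex} on a locally compact metric space $X$ we mean an object
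$F$ of the bounded below derived category of sheaves of abelian groups on
$X$. It is {\em nonnegative} if its cohomology sheaves $\cH^jF$ vanish for
$j<0$. For a closed subset $A\subset X$ we put
$$
    H^i(X,A;F):=H^i_c(X\setminus A;F),
$$
and we omit $A$ when it is empty. The spaces we use are compact or carry
complexes with compact support, so this is the usual relative cohomology.
We often denote a restriction or pull-back of $F$ by $F$ again, or drop it
from the notation. A complex on a compact subset of $\R^k$ is identified
with its extension by zero. Given a map $g:X\to\R^r$ we write
$X_\Gamma:=g^{-1}(\Gamma)$ and $X_w:=g^{-1}(w)$.

We use the following standard facts, see~\cite[Ch.~II]{KS}. Direct images
by proper maps commute with base change. They preserve nonnegativity, and
so do pull-backs. If $F$ is nonnegative, then $H^0(X,A;F)$ is the group of
sections of $\cH^0F$ with compact support disjoint from $A$. Finally,
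cohomology is continuous for decreasing intersections of compact sets, and
cohomology with compact supports is continuous for increasing unions of
open sets.

\begin{definition}
A closed set $W$ with $A\subset W\subset X$ {\em detects} $H^i(X,A;F)$ if
the natural map $H^i(X,W;F)\to H^i(X,A;F)$ is zero.
\end{definition}

Equivalently, the restriction $H^i(X,A;F)\to H^i(W,A;F)$ is injective. The
property is preserved when $W$ is enlarged or $A$ is shrunk.

The next two lemmas are proved in \S\ref{sec:leray} and \S\ref{sec:glue}.
The first passes from the fibers of a map to its total space.

\begin{lemma}\label{lem:leray}
Let $K$ be compact, $g:K\to\R^r$ continuous, $F$ a nonnegative complex on
$K$, and $i\ge1$. Let $C_{-1}\subset C_0\subset\cdots\subset C_{i-1}$ be
closed subsets of $K$ such that $(C_j)_w$ detects
$H^j(K_w,(C_{j-1})_w;F)$ for all $w\in\R^r$ and $0\le j<i$. Then:
\begin{description}
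\item[(i)] $C_{i-1}$ detects $H^{i-1}(K,C_{-1};F)$.
\item[(ii)] A class in $H^i(K,C_{i-1};F)$ whose restriction to
$H^i(K_w,(C_{i-1})_w;F)$ is zero for all $w$ maps to zero in
$H^i(K,C_{-1};F)$.
\end{description}
\end{lemma}

The second will lower the cohomological degree.

\begin{lemma}\label{lem:glue}
Let $I$ and $V$ be compact, $\psi:I\to V$ and $g:V\to\R^r$ continuous, and
$F$ a complex on $V$. Let $G$ be the cone of
$Rg_*F\to R(g\psi)_*\psi^*F$. Consider closed sets
$\Gamma_0\subset\Gamma\subset\R^r$, $C\subset V_\Gamma$,
$D\subset I_\Gamma$ and $A\subset C\cap V_{\Gamma_0}$, with
$\psi(D)\subset C$, and a class $\alpha\in H^i(V,C;F)$. Assume that
\begin{description}
\item[(a)] $\Gamma$ detects $H^{i-1}(\R^r,\Gamma_0;G)$,
\item[(b)] $D$ detects $H^{i-1}(I_\Gamma;F)$,
\item[(c)] $\alpha$ maps to zero in $H^i(V_\Gamma,C;F)$,
\item[(d)] $\alpha$ maps to zero in $H^i(I,D;F)$.
\end{description}
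Then $\alpha$ maps to zero in $H^i(V,A;F)$.
\end{lemma}

\subsection{Lists of basic sets}

Complexes appear only in the proofs. The algorithm handles the polynomials
from which they are built.

A {\em basic set} $B$ with parameters $z\in\R^p$ is given by finitely many
real polynomials $g_j(z,y)$ and by a projection $\pi$ onto $k\ge1$ distinct
coordinates of $y$. We put
$$
     B_z:=\{y\mid g_j(z,y)\ge0\mbox{ for all }j\}.
$$
A {\em list} $\cB$ is a nonempty finite collection of basic sets with the
same $p$ and $k$. It has {\em size} $(N,\delta,M)$ if it has at most $M$
members, and each of them involves at most $N$ variables, parameters
included, and satisfies $\sum_j\max\{1,\deg g_j\}\le\delta$. We always take
$N,\delta,M\ge2$.

Fix an abelian group $\Lambda$; no construction below depends on it. We
say that a complex $F$ on $\R^k$ is {\em generated by $\cB_z$} if all the
sets $B_z$, for $B\in\cB$, are compact and $F$ is obtained from the
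complexes $R\pi_*\Lambda_{B_z}$ by finitely many shifts and cones. Such a
complex has compact support. The number of cones and the maps used to form
them will play no role.

\subsection{Towers}

A {\em tower} is a system of real polynomial equations in variables of
three kinds: {\em inputs}, {\em free} variables, and {\em bound} variables.
The bound variables are divided into consecutive blocks. Each block
$u=(u_1,u_2,\ldots)$ has an exponent $e\ge1$ and one equation
$$
       u_l^e=g_l
$$
for each of its variables. Here $g_l$ depends on the inputs, the free
variables, the earlier blocks and $u$, and its total degree in $u$ is less
than $e$. A tower also has {\em outputs}, which are linear forms in its
variables. Its {\em degree} is the largest total degree of its equations,
or $1$ if it has none.

A {\em family} $\cT$ is a finite set of towers with the same numbers of
inputs and of outputs. For a set $P$ of complex inputs, let $\cT[P]$ be the
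Zariski closure of the set of outputs of all complex solutions, with input
in $P$, of the towers in $\cT$. Substituting the outputs of one tower for
the inputs of another gives a tower. In this operation the numbers of free
and of bound variables add, and the degree does not exceed the larger of
the two degrees. We write $\cT'\circ\cT$ for the family of all towers
obtained by feeding a member of $\cT$ into a member of $\cT'$.

\begin{lemma}\label{lem:tower}
\begin{description}
\item[(i)] If $\overline P$ is the Zariski closure of $P$, then
$\cT[\overline P]=\cT[P]$. Hence $\cT'[\cT[P]]=(\cT'\circ\cT)[P]$.
\item[(ii)] Assume that the towers in $\cT$ have degree at most $\delta$
and at most $N$ variables, of which at most $m$ are free. If $P$ is a
point, then $\cT[P]$ has dimension at most $m$ and degree at most
$|\cT|\,\delta^N$.
\end{description}
\end{lemma}

\begin{proof}
The equations of a block are monic, with pairwise coprime leading monomials
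$u_l^e$. So the coordinate ring of a tower is a free module of finite rank
over the polynomial ring in its inputs and free variables. The projection
from the solution set to the space of inputs is therefore flat, and hence
open for the Zariski topology. For an open continuous map the preimage of
$\overline P$ is the closure of the preimage of $P$. This gives~(i). The
solutions with a given input form a set that is finite over the space of
free variables. Its degree is at most $\delta^N$ by B\'ezout's
inequality~\cite{Heintz}. Neither dimension nor degree increases on passing
to the closure of a linear image, which gives~(ii).
\end{proof}

\subsection{Critical points}

Let $B$ belong to a list $\cB$ of size $(N,\delta,M)$ and let
$\phi\in\R^k$. The {\em critical tower} of $B$ in the direction $\phi$ has
inputs $z$, free variables $t=(t_1,t_2,t_3)$, output $\pi y$, and the
single block of equations
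\begin{equation}\label{eq:crit}
   y_l^{2\delta+1}=t_2\,\frac{\partial}{\partial y_l}
     \prod_j\big(g_j(z,y)+t_1\big)+t_3\,(\pi^{\rm t}\phi)_l .
\end{equation}
Here $\pi^{\rm t}$ is the transpose of $\pi$. To form the family
$\Crit(\cB)$ we draw $\phi_0,\ldots,\phi_p$ independently from $[0,1]^k$
and take the critical towers of all $B\in\cB$ in these $p+1$ directions.
The following is proved in \S\ref{sec:morse}.

\begin{proposition}\label{prop:morse}
For $z\in\R^p$ let $E_z\subset\R^k$ be the Euclidean closure of the set of
outputs of the real solutions, with input $z$, of the towers in
$\Crit(\cB)$. With probability one the following holds. For all
$z\in\R^p$ and all nonnegative complexes $F$ generated by $\cB_z$, the
support of every nonzero section of $\cH^0F$ meets $E_z$.
\end{proposition}

\subsection{Elimination and compact approximation}

We need three algorithms from the book of Basu, Pollack and Roy,
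see~\cite[Theorems~13.22, 14.16 and~5.43, and Ch.~11]{BPR}.

\begin{theorem}\label{thm:bpr}
Let $s$ polynomials of degree at most $d$ be given.
\begin{description}
\item[(i)] If they have $n$ variables, their realizable sign conditions can
be listed with cost $(sd)^{\Oh(n)}$.
\item[(ii)] Let $\Phi(x,\e,y)$ be a quantifier-free formula in these
polynomials, with $x\in\R^k$, $\e\in\R$ and $y\in\R^n$. A quantifier-free
formula equivalent to $\forall\e\,\exists y\,\Phi$ can be computed with
$(sd)^{\Oh(nk)}$ operations and evaluations of the Boolean part of $\Phi$.
This quantity also bounds the length of the result and the number and
degrees of its polynomials.
\item[(iii)] A closed and bounded set defined by these polynomials in $n$
variables can be triangulated with cost $(sd)^{2^{\Oh(n)}}$.
\end{description}
The algorithms work over any ordered domain. The bit lengths of integer
coefficients, and the degrees of coefficients that are polynomials in
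parameters, are multiplied by factors within the same bounds.\qed
\end{theorem}

We also need a construction of Gabrielov and Vorobjov~\cite[\S1]{GV}. Write
$S\subset\R^n$ as a union of realizations of sign conditions. In each of
them replace $g>0$, $g<0$ and $g=0$ by $g\ge\eta$, $g\le-\eta$ and
$-\e\le g\le\e$, respectively, and add the inequality $\eta\|x\|^2\le1$.
Let $S(\e,\eta)$ be the union of the resulting sets. In what follows,
$a_1\ll a_2\ll\cdots\ll1$ means that each number is positive and
sufficiently small in terms of those to its right.

\begin{theorem}\label{thm:gv}
For $\e_0\ll\eta_0\ll\cdots\ll\e_{\ell+1}\ll\eta_{\ell+1}\ll1$, the compact
set $\bigcup_{a=0}^{\ell+1}S(\e_a,\eta_a)$ and the set $S$ have isomorphic
homology groups in all degrees $j\le\ell$.\qed
\end{theorem}

Sign conditions with empty realization may be included in the union. By
compactness they contribute nothing when $\e\ll\eta$.

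\section{Computing a detecting set of small dimension}\label{sec:algorithm}

The algorithm $\Det$ of this section receives an integer $i\le\ell+1$ and a
list $\cB$. It returns a family $\cT$ with inputs $(z,a)\in\C^p\times\C^k$
and outputs $(z,x)\in\C^p\times\C^k$, the parameters $z$ being passed on
unchanged. For such a family, $z\in\R^p$ and $A\subset\R^k$ we put
$$
   \cT_z(A):=\big\{x\in\R^k\mid (z,x)\in\cT[\{z\}\times A]\big\}.
$$

We first describe a tree attached to $\cB$. A {\em node} $\cV$ is a tower
whose inputs $\zeta$ include $z$ and two distinguished variables $\theta$
and $R$. We write $u$ for the vector of all its free and bound variables,
and $r$ for the number of free ones. Its output is a coordinate projection
$\rho u\in\R^k$. For real $\zeta$ let
$$
   V_\zeta:=\{u\mbox{ real}\mid (\zeta,u)\mbox{ solves }\cV
                 \mbox{ and }\|u\|^2\le R\}.
$$
This compact set is defined by two inequalities, the first being that the
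sum of the squares of the equations is at most zero. The list $\cB^\cV$ has
parameters $\zeta$ and consists of the sets
\begin{equation}\label{eq:BV}
   \big\{(y,u)\mid y\in B_z,\ u\in V_\zeta,\
        \|\pi y-\rho u\|^2\le\theta^2\big\},\qquad B\in\cB,
\end{equation}
with their projections onto $u$.

The {\em root} has inputs $(z,\theta,R)$, $k$ free variables, no equations,
and $\rho$ equal to the identity. A node with $r\le7$ is a {\em leaf}. If
$r\ge8$, let $\sigma u$ be the vector of the first $r':=\lfloor r/2\rfloor$
free variables. Then $\cV$ has children of two kinds.

The {\em fiber child} $\cV^0$ has inputs $(\zeta,w)$ with $w\in\R^{r'}$. It
is obtained by making $\sigma u$ a first block of bound variables, with
equations $\sigma u=w$. Its $u$, $\rho$, $\theta$ and $R$ are those of
$\cV$.

There is one {\em polar child} $\cV^\beta$ for each tower $\beta$ in
$\Crit(\cB^{\cV^0})$. The tower $\beta$ has inputs $(\zeta,w)$, free
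variables $t$, and bound variables that we rename $(\tilde y,\tilde u)$. We
obtain $\cV^\beta$ by declaring $w$ free and taking
$\zeta':=(\zeta,\theta',R')$ as inputs, where $\theta'$ and $R'$ are new
distinguished variables. Thus its free and bound variables are
$v=(w,t,\tilde y,\tilde u)$. We put $\tau v:=\tilde u$, take $\rho\tau v$
as its output, and write $V^\beta_{\zeta'}$ for its compact set.

A node is linked to its polar children by the basic sets
\begin{equation}\label{eq:link}
   \big\{(y,u,v)\mid (y,u)\mbox{ is in the set \eqref{eq:BV}},\
   v\in V^\beta_{\zeta'},\ \|u-\tau v\|^2\le(\theta'-\theta)^2\big\}.
\end{equation}
They give two further kinds of list. The list $\cG$ has parameters
$\zeta'$. It consists of the sets~\eqref{eq:BV} and~\eqref{eq:link}, for
all $B$ and $\beta$, projected onto $\sigma u$. The list $\cJ^\beta$ has
parameters $(\zeta',w)$. It consists of the sets~\eqref{eq:link}, for all
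$B$, cut by the condition $\|\sigma u-w\|^2\le0$ and projected onto
$(u,v)$. (This parameter $w$ is independent of the coordinates of $v$.)

For a family $\cA$, we denote by $\cA\out{\cdots}$ the family with the same
equations and with the outputs displayed between the brackets. We also
abbreviate
$$
   \Sweep(\cL):=\Det(i-1,\cL)\circ\cdots\circ\Det(0,\cL).
$$
The algorithm attaches to each node a family $\cA^\cV$ with inputs $(z,a)$
and outputs $(\zeta,u)$. One may think of these outputs as marked points of
$V_\zeta$. Each use of $\Crit$ draws new random numbers.
\bigskip

\noindent
\begin{minipage}{\textwidth}
\linea
{\bf Algorithm 1.} $\Det$
\linea
{\bf Input:}\quad an integer $i$ and a list $\cB$

{\bf Preconditions:}\quad $0\le i\le\ell+1$
\linea
\begin{tabbing}
\qquad\=\qquad\=\qquad\=\kill
if $i=0$ then\\
\>return the identity and the towers of $\Crit(\cB)$, with outputs
   $(z,\pi y)$\\
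build the tree of $\cB$\\
$\cA^{\rm root}:=\{$the tower with free variables $\theta,R$ and outputs
   $(z,\theta,R,a)\}$\\
$\cT:=\emptyset$\\
for all nodes $\cV$, parents before children\\
\>$\cT:=\cT\cup\cA^\cV\out{z,\rho u}$\\
\>if $\cV$ is a leaf then\\
\>\>add to $\cT$ the towers of $\{\cV\}\circ\cA^\cV\out{\zeta}$, with $z$
     prefixed to their outputs\\
\>else\\
\>\>let $\cA$ be $\cA^\cV$ with two more free variables $\theta',R'$\\
\>\>$\cC:=\Det(i-1,\cG)\circ\cA\out{\zeta',\sigma u}$
     \`outputs $(\zeta',w)$\\
\>\>for all polar children $\cV^\beta$\\
\>\>\>$\cD^\beta:=\Sweep(\cJ^\beta)\circ\cC\out{\zeta',w,0,0}$
     \`outputs $(\zeta',w,u,v)$\\
\>\>\>$\cA^{\cV^\beta}:=\cD^\beta\out{\zeta',v}$\\
\>\>$\cA':=\cA\out{\zeta,\sigma u,u}\cup
     \bigcup_\beta\cD^\beta\out{\zeta,w,u}$\\
\>\>$\cA^{\cV^0}:=\Sweep(\cB^{\cV^0})\circ\cA'$
     \`outputs $(\zeta,w,u)$\\
return $\cT$
\end{tabbing}
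\linea
{\bf Output:}\quad a family $\cT$

{\bf Postconditions:}\quad $P\subset\cT[P]$ for all $P$. With probability
one, for all $z\in\R^p$, all nonnegative complexes $F$ generated by
$\cB_z$, and all nonempty closed sets $A\subset\R^k$, the set $\cT_z(A)$
detects $H^i(\R^k,A;F)$.
\linea
\end{minipage}
\bigskip

\begin{proposition}\label{prop:detector}
Algorithm $\Det$ satisfies its postconditions. If $\cB$ has size
$(N,\delta,M)$, the returned family has $(MN)^{\Oh(\log^iN)}$ members. Each
of them has degree $\delta N^{\Oh(1)}$ and $\Oh(N\log^{2i}N)$ variables, of
which $\Oh(\log^iN)$ are free. The cost is
$$
      M^{\Oh(\log^iN)}(\delta N)^{\Oh(N\log^{2i}N)}.
$$
\end{proposition}

We prove the proposition by induction on $i$. For $i=0$ the bounds are
clear. Moreover $\cT_z(A)$ contains $A\cup E_z$, so that
$H^0(\R^k,\cT_z(A);F)=0$ by Proposition~\ref{prop:morse}.

From now on let $i\ge1$. The algorithm makes finitely many calls to $\Crit$
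and to $\Det(j,\cdot)$ with $j<i$. Each of them succeeds with probability
one, whatever the earlier random choices were. We assume that all of them
succeed, and begin by recording what $\Sweep$ achieves.

\begin{lemma}\label{lem:sweep}
Let $\cL$ be a list with parameters $(\zeta,w)$ and projections onto
$\R^m$, and fix a real $\zeta$. Let $K\subset\R^m$ be compact,
$g:K\to\Gamma\subset\R^{r'}$ continuous, and $F$ a nonnegative complex on
$K$ such that $F|_{K_w}$ is generated by $\cL_{\zeta,w}$ for all
$w\in\Gamma$. Let $Y$ be a Zariski closed set containing
$\{\zeta\}\times\Gamma\times\{0\}$, and put
$$
  C:=\{u\in K\mid(\zeta,g(u),u)\in Y\},\qquad
  C':=\{u\in K\mid(\zeta,g(u),u)\in\Sweep(\cL)[Y]\}.
$$
Then $C\subset C'$, and both conclusions of Lemma~\ref{lem:leray} hold with
$C_{-1}=C$ and $C_{i-1}=C'$.
\end{lemma}

\begin{proof}
Put $Y_{-1}:=Y$ and $Y_j:=\Det(j,\cL)[Y_{j-1}]$. These sets increase, and
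$Y_{i-1}=\Sweep(\cL)[Y]$ by Lemma~\ref{lem:tower}. For $w\in\Gamma$ let
$Y_{j,w}$ be the set of real $u$ with $(\zeta,w,u)\in Y_j$. It is closed
and contains $0$. By the postcondition of $\Det(j,\cL)$, it detects
$H^j(\R^m,Y_{j-1,w};F|_{K_w})$. So the closed sets
$C_j:=\{u\in K\mid(\zeta,g(u),u)\in Y_j\}$ satisfy the hypothesis of
Lemma~\ref{lem:leray}.
\end{proof}

Fix $z$, $F$ and $A$ as in the postconditions. Put $P:=\{z\}\times A$ and
$W:=\cT_z(A)$, and fix a class in $H^i(\R^k,W;F)$. We must show that it
maps to zero in $H^i(\R^k,A;F)$. By continuity it comes from a class
$$
     \alpha\in H^i(\R^k,W^{\theta_0};F)
$$
for some $\theta_0>0$, where $W^{\theta_0}$ is the closed
$\theta_0$-neighborhood of $W$.

For a node $\cV$ and a real $\zeta$, let $A^\cV_\zeta$ be the set of real
$u$ with $(\zeta,u)\in\cA^\cV[P]$. The first instruction in the main loop
ensures that
\begin{equation}\label{eq:marked}
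      \rho(A^\cV_\zeta)\subset W.
\end{equation}
Call $\zeta$ {\em admissible} if $A^\cV_\zeta\ne\emptyset$ and
$0\le\theta<\theta_0$. Its $z$-component is then the point $z$ fixed above.
For admissible $\zeta$ consider the compact set
$$
    X:=\{(x,u)\in\R^k\times V_\zeta\mid\|x-\rho u\|\le\theta\}.
$$
Let $F^\cV$ be the complex on $V_\zeta$ obtained by pulling $F$ back to $X$
and taking the direct image. It is nonnegative, and by base change it is
generated by $\cB^\cV_\zeta$. If $C\subset V_\zeta$ is closed and
$\rho(C)\subset W$, then $(x,u)\mapsto x$ sends the part $X_C$ of $X$ over
$C$ into $W^{\theta_0}$. So $\alpha$ pulls back to a class
$$
    \alpha_C\in H^i(X,X_C;F)=H^i(V_\zeta,C;F^\cV).
$$
These classes correspond to each other when $C$ is shrunk. We write
$\alpha^\cV_\zeta$ for the one with $C=V_\zeta\cap A^\cV_\zeta$.

\begin{lemma}\label{lem:vanish}
For all nodes $\cV$ and all admissible $\zeta$ we have
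$\alpha^\cV_\zeta=0$.
\end{lemma}

\begin{proof}
We work from the leaves to the root, and write $V:=V_\zeta$. Inclusions
between sets produced by towers will follow from Lemma~\ref{lem:tower}(i).

If $\cV$ is a leaf, the towers added to $\cT$ ensure that
$\rho(V)\subset W$. So $\alpha^\cV_\zeta$ is the image of
$\alpha_V\in H^i(V,V;F^\cV)=0$.

Now assume that $\cV$ is not a leaf and that the lemma holds for its
children. We will apply Lemma~\ref{lem:glue} to $F^\cV$ with $g=\sigma$.
Note that the compact set of the fiber child at $(\zeta,w)$ is the fiber
$V_w$, and that its complex is the restriction of $F^\cV$ to $V_w$.

\smallskip\noindent
{\bf Choice of $I$.} Choose $\theta'$ with $\theta<\theta'<\theta_0$. Let
$Q$ be the set of all points $\tau v$, where $v$ is a real solution of the
equations of some polar child at $\zeta$. Apply
Proposition~\ref{prop:morse} to $\cB^{\cV^0}$. It shows that, for every
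$w\in\R^{r'}$, the support of every nonzero element of $H^0(V_w;F^\cV)$
meets the Euclidean closure $\overline Q$. The compact set
$\overline Q\cap V$ is covered by finitely many balls of radius
$\theta'-\theta$ centered at points of $Q$. Put
$$
  I^\beta:=\{(u,v)\in V\times V^\beta_{\zeta'}\mid
        \|u-\tau v\|\le\theta'-\theta\},\qquad
  I:=\coprod_\beta I^\beta,\qquad\psi(u,v):=u.
$$
We can then fix $R'$ so large that $\psi(I)\supset\overline Q\cap V$. With
this choice the map $H^0(V_w;F^\cV)\to H^0(I_w;F^\cV)$ is injective for all
$w$. Its kernel is the stalk at $w$ of $\cH^{-1}G$, where $G$ is the cone in
Lemma~\ref{lem:glue}. Hence $G$ is nonnegative. By base change it is
generated by $\cG_{\zeta'}$.

\smallskip\noindent
{\bf Condition (a).} Let $\Gamma_0$ be the closure of the nonempty set
$\sigma(A^\cV_\zeta)$, and let $\Gamma$ be the set of real $w$ with
$(\zeta',w)\in\cC[P]$. Since $\theta'$ and $R'$ are free in $\cA$, the set
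$\Gamma$ contains $\Det(i-1,\cG)_{\zeta'}(\Gamma_0)$. So it detects
$H^{i-1}(\R^{r'},\Gamma_0;G)$.

\smallskip\noindent
{\bf Condition (b).} Let $D$ be the disjoint union of the sets
$$
   D^\beta:=\{(u,v)\in I^\beta_\Gamma\mid
          (\zeta',\sigma u,u,v)\in\cD^\beta[P]\}.
$$
The pull-back of $F^\cV$ to $I^\beta_w$ is generated by
$\cJ^\beta_{\zeta',w}$. By Lemma~\ref{lem:sweep}, with
$Y=\cC\out{\zeta',w,0,0}[P]$, the set $D^\beta$ detects
$H^{i-1}(I^\beta_\Gamma;F^\cV)$.

Observe that $\cD^\beta[P]$ contains $(\zeta',w,0,0)$ for all $w\in\Gamma$.
It follows that $\cA'[P]$ contains $\{\zeta\}\times\Gamma\times\{0\}$, that
$(\zeta,w)$ is admissible for $\cV^0$ for all $w\in\Gamma$, and that
$\zeta'$ is admissible for all $\cV^\beta$.

\smallskip\noindent
{\bf Condition (c).} Apply Lemma~\ref{lem:sweep} to $K=V_\Gamma$,
$\cL=\cB^{\cV^0}$ and $Y=\cA'[P]$. We get closed sets
$C\subset C'\subset V_\Gamma$. By the definition of $\cA'$, the set $C$
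contains $V\cap A^\cV_\zeta$ and $\psi(D)$. For $w\in\Gamma$ we have
$C'_w=V_w\cap A^{\cV^0}_{\zeta,w}$. So $\rho(C')\subset W$
by~\eqref{eq:marked}, and $\alpha_{C'}$ and $\alpha_C$ are defined. The
restriction of $\alpha_{C'}$ to the fiber over $w\in\Gamma$ is
$\alpha^{\cV^0}_{\zeta,w}$, which is zero by induction. By
Lemma~\ref{lem:leray}(ii), $\alpha_C$ maps to zero in
$H^i(V_\Gamma,C;F^\cV)$.

\smallskip\noindent
{\bf Condition (d).} By base change, $H^i(I^\beta,D^\beta;F^\cV)$ is the
cohomology with coefficients in $F$ of
$$
   X':=\{(x,u,v)\mid(u,v)\in I^\beta,\ \|x-\rho u\|\le\theta\}
$$
relative to its part over $D^\beta$. The image of $\alpha_C$ in this group
is the pull-back of $\alpha$ by $(x,u,v)\mapsto x$. On $X'$ we have
$$
   \|x-\rho\tau v\|\le\|x-\rho u\|+\|u-\tau v\|\le\theta'.
$$
So $(x,u,v)\mapsto(x,v)$ maps $X'$ into the set $X$ of the child
$\cV^\beta$ at $\zeta'$. It maps the part over $D^\beta$ into the part over
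$A^{\cV^\beta}_{\zeta'}$. The image of $\alpha_C$ is thus a pull-back of
$\alpha^{\cV^\beta}_{\zeta'}$, which is zero by induction.

\smallskip
Since $V\cap A^\cV_\zeta\subset C\cap V_{\Gamma_0}$, Lemma~\ref{lem:glue}
shows that $\alpha_C$ maps to zero in $H^i(V,V\cap A^\cV_\zeta;F^\cV)$. That
is, $\alpha^\cV_\zeta=0$.
\end{proof}

The cost analysis rests on the next lemma.

\begin{lemma}\label{lem:size}
The tree has depth $\Oh(\log N)$ and each node has $(MN)^{\Oh(1)}$
children. All the lists $\cB^\cV$, $\cG$ and $\cJ^\beta$ have size
$$
     \big(\Oh(N\log N),\ \delta N^{\Oh(1)},\ (MN)^{\Oh(1)}\big).
$$
The first two entries also bound the number of variables and the degree of
each node.
\end{lemma}

\begin{proof}
The children of a node with $r\ge8$ have $\lceil r/2\rceil$ or
$\lfloor r/2\rfloor+3$ free variables. Both numbers are at most $7r/8$,
which gives the depth. The sets~\eqref{eq:BV} are always formed with the
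original list $\cB$. So $\cB^\cV$ has at most $M$ members, and a child has
at most $2N+5$ more variables than its parent. This gives the bounds on the
numbers of variables, of children and of members. If a node has degree
$\delta_1$, its polar children have degree $\Oh(\delta+\delta_1)$
by~\eqref{eq:crit}. After $\Oh(\log N)$ generations the degree is at most
$\delta N^{\Oh(1)}$. The bound for the lists follows, since each of their
members adds $\Oh(1)$ inequalities to those of some $B\in\cB$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:detector}]
The root contributes a tower with outputs $(z,a)$, which gives the first
postcondition. At the root take $\theta=0$, and take $R$ so large that the
ball $V_\zeta$ contains the support of $F$. Then $F^\cV=F$ and
$A\subset A^\cV_\zeta$. By Lemma~\ref{lem:vanish}, $\alpha$ maps to zero in
$H^i(\R^k,A;F)$. This is the second postcondition.

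A tower attached to a child is obtained from one tower attached to its
parent by adding two free variables and composing with at most $2i+1$
towers returned by recursive calls. So a member of $\cT$ is composed of
$\Oh(\log N)$ such towers, $\Oh(\log N)$ further free variables, and at
most one leaf. By induction and Lemma~\ref{lem:size}, a recursive call
returns $(MN)^{\Oh(\log^{i-1}N)}$ towers of degree $\delta N^{\Oh(1)}$,
with $\Oh(N\log^{2i-1}N)$ variables, of which $\Oh(\log^{i-1}N)$ are free.
The tree has $(MN)^{\Oh(\log N)}$ nodes. The bounds for $\cT$ follow.

Finally, the algorithm only adds, multiplies and differentiates
polynomials, and substitutes linear forms in them. Including the recursive
calls, it builds $(MN)^{\Oh(\log^iN)}$ towers and basic sets. In the dense
representation each of them costs $(\delta N)^{\Oh(N\log^{2i}N)}$.
\end{proof}

\section{Computing the homology groups of semialgebraic and projective sets}
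\label{sec:betti}

We first apply $\Det$ to the constant sheaf on a union of basic sets.

\begin{proposition}\label{prop:pair}
Let $\cB$ be a list whose projections are all the identity of $\R^n$, and
let $S_z:=\bigcup_{B\in\cB}B_z$. Within the bounds of
Proposition~\ref{prop:detector} for $i=\ell+1$, one can compute families
$\cT$ and $\cT'$ for which the following holds with probability one.
Whenever $S_z$ is compact, the sets
$$
    K:=S_z\cap\cT_z(\{0\})\ \subset\ K':=S_z\cap\cT'_z(\{0\})
$$
satisfy, for all $j\le\ell$,
\begin{equation}\label{eq:image}
   H^j(S_z;\Lambda)\cong{\rm Im}\big(H^j(K';\Lambda)\to H^j(K;\Lambda)\big)
\end{equation}
by restriction, for every $\Lambda$. Moreover, with integer coefficients,
\begin{equation}\label{eq:cancel}
   H_j(K')\oplus H_{j-1}(K)\cong
   H_j(S_z)\oplus H_{j-1}(S_z)\oplus H_j(K',K).
\end{equation}
\end{proposition}

\begin{proof}
Let $\cB'$ be the list of all intersections of at most $\ell+3$ members of
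$\cB$. Put
$$
   \cT:=\bigcup_{i\le\ell+1}\Det(i,\cB'),\qquad\cT':=\cT\circ\cT.
$$
The sheaf $\Lambda_{S_z}$ is resolved by the Mayer--Vietoris complex of the
closed cover $\{B_z\}$. Its term of degree $a$ is the sum of the constant
sheaves on the $(a+1)$-fold intersections. Let $F$ be obtained by deleting
the terms of degree greater than $\ell+2$. Then $F$ is nonnegative and
generated by $\cB'_z$. The cone of $\Lambda_{S_z}\to F$ has cohomology
sheaves only in degree $\ell+2$. So for closed $A$ and $i\le\ell+1$ we have
a natural isomorphism $H^i(\R^n,A;F)\cong H^i(S_z,S_z\cap A;\Lambda)$.

By Proposition~\ref{prop:detector} with $A=\{0\}$, the set $K$ detects
$H^j(S_z)$. By the same proposition with $A=\cT_z(\{0\})$, the set $K'$
detects $H^{j+1}(S_z,K)$. The first fact says that $H^j(S_z)\to H^j(K)$ is
injective. Its image clearly lies in that of $H^j(K')$. Conversely, suppose
that a class on $K$ extends to $K'$. Its coboundary in $H^{j+1}(S_z,K)$
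restricts to zero in $H^{j+1}(K',K)$, and so it is zero. Hence the class
extends to $S_z$. This proves~\eqref{eq:image}.

Now take $\Lambda=\Z/q$ with $q\ge1$. The sets involved are compact and
semialgebraic, so their cohomology groups are finite. The exact sequence of
$(K',K)$ and~\eqref{eq:image} give
$$
   |H^j(K',K)|=\frac{|H^{j-1}(K)|}{|H^{j-1}(S_z)|}\cdot
               \frac{|H^j(K')|}{|H^j(S_z)|}.
$$
Let $U_j$ and $U'_j$ be the two sides of~\eqref{eq:cancel}. By the
universal coefficient theorem, the last equality says that
$$
  |{\rm Hom}(U_j,\Z/q)|\,|{\rm Ext}(U_{j-1},\Z/q)|=
  |{\rm Hom}(U'_j,\Z/q)|\,|{\rm Ext}(U'_{j-1},\Z/q)|.
$$
A finitely generated abelian group $U$ is determined by the numbers
$|{\rm Hom}(U,\Z/q)|$. So $U_j\cong U'_j$, by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
We may assume $S\neq\emptyset$. Take the sign conditions realized at points
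of $S$ and make their inequalities weak. The resulting basic sets cover
$S$, and they lie in $S$ because of the form of its defining formula. They
form a list without parameters, of size $(\Oh(n),\Oh(sd),(sd)^{\Oh(n)})$.
Take $Z:=\cT[\{0\}]$ and $Z':=\cT'[\{0\}]$ in
Proposition~\ref{prop:pair}, and apply Lemma~\ref{lem:tower}(ii).
\end{proof}

Next we turn small dimension into few variables. Since
Theorem~\ref{thm:gv} introduces parameters, and we want to iterate, we
allow parameters in the input.

\begin{proposition}\label{prop:reduce}
Let $S\subset\R^p\times\R^n$, with $p=\Oh(1)$, be defined by $s$ polynomials
of degree at most $d$. With cost $(sd)^{\Oh(n\log^{3\ell+4}n)}$ one can
compute semialgebraic sets
$$
   S^1,S^2,S^3\subset\R^{p+2\ell+4}\times\R^{n'},\qquad
   n'=\Oh(\log^{\ell+1}n),
$$
for which the following holds with probability one. For all $z\in\R^p$ and
$z'=(z,\e_0,\eta_0,\ldots,\e_{\ell+1},\eta_{\ell+1})$ with
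$\e_0\ll\cdots\ll\eta_{\ell+1}\ll1$ (in terms of $z$), the three fibers
over $z'$ are compact and
\begin{equation}\label{eq:reduce}
   H_j(S^2_{z'})\oplus H_{j-1}(S^1_{z'})\cong
   H_j(S_z)\oplus H_{j-1}(S_z)\oplus\widetilde H_j(S^3_{z'})
   \qquad(0\le j\le\ell).
\end{equation}
The bound for the cost also holds for the lengths of the three formulas and
for the number and degrees of their polynomials.
\end{proposition}

\begin{proof}
List the sign conditions realized on $S$ and perform the construction of
Theorem~\ref{thm:gv}. This gives a list with parameters $z'$ and size
$(\Oh(n),\Oh(sd),(sd)^{\Oh(n)})$; if $S$ is empty we use a single empty
basic set. For $z'$ as in the statement, its union $T_{z'}$ is compact and
has the homology of $S_z$ up to degree $\ell$. Apply
Proposition~\ref{prop:pair} to this list.

As $z'$ varies, all the sets $K'$ lie in one real algebraic set of dimension
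at most $m$, where $m=\Oh(\log^{\ell+1}n)$ is the number of parameters plus
the largest number of free variables in $\cT'$. Draw a linear map
$\Theta:\R^n\to\R^{2m+1}$ at random. The differences of two points of that
set form a semialgebraic set of dimension at most $2m$, and vanishing at a
nonzero vector imposes $2m+1$ independent conditions on $\Theta$. So with
probability one $\Theta$ is injective on every $K'$. We take
$n':=2m+2$ and
$$
  S^1_{z'}:=\Theta(K)\times\{0\},\qquad S^2_{z'}:=\Theta(K')\times\{0\}.
$$
We let $S^3_{z'}$ be the union of $S^2_{z'}$, the point $(0,1)$, and the
segments joining this point to $S^1_{z'}$. Its reduced homology is
$H_*(K',K)$, so~\eqref{eq:reduce} follows from~\eqref{eq:cancel}.

It remains to compute formulas. The set of complex outputs of a tower at a
given input is constructible, so its Zariski and Euclidean closures agree.
Also $T_{z'}$ is compact. Therefore $\xi\in\Theta(K)$ if and only if, for
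some tower in $\cT$,
$$
  \forall\e>0\ \exists x\in T_{z'}\ \exists u:\quad
  \Theta x=\xi\mbox{ and }\|x-x(u)\|^2<\e.
$$
Here $u$ ranges over the complex solutions of the tower with input
$(z',0)$, and $(z',x(u))$ is the output. Separate real and imaginary parts.
The formula then has $\Oh(\log^{\ell+1}n)$ free variables $(z',\xi)$ and
$\Oh(n\log^{2\ell+2}n)$ existential variables. The number and the degrees
of its polynomials are at most $(nsd)^{\Oh(1)}$. By
Theorem~\ref{thm:bpr}(ii) its quantifiers can be eliminated with cost
$$
   (nsd)^{\Oh(n\log^{3\ell+3}n)}\le(sd)^{\Oh(n\log^{3\ell+4}n)}.
$$
There are $(sd)^{\Oh(n\log^{\ell+1}n)}$ towers, so the same bound holds for
$S^1$, and likewise for $S^2$. A formula for the segments in $S^3$ is
obtained from the one for $\Theta(K)$ by substituting $\xi/(1-\lambda)$ for
$\xi$, where $\lambda\in[0,1)$ is the last coordinate, and clearing
denominators.
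\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (i) and (ii)]
Apply Proposition~\ref{prop:reduce} to $S$, then to the three resulting
sets, and then to the nine sets obtained from these. We get $27$ sets with
$6\ell+12$ parameters. The numbers of variables after each round, not
counting the parameters, are
$$
  n_1=\Oh(\log^{\ell+1}n),\quad
  n_2=\Oh\big((\log\log n)^{\ell+1}\big),\quad
  n_3=\Oh\big((\log\log\log n)^{\ell+1}\big).
$$

Order the parameters as $a_1\ll\cdots\ll a_{6\ell+12}\ll1$, those of later
rounds being smaller. By Hardt's triviality theorem~\cite{Hardt}, the
parameter space has a finite semialgebraic partition over whose pieces all
our sets are trivial. One of these pieces contains all the tuples that are
sufficiently small in the sense of $\ll$. All the
relations~\eqref{eq:reduce} hold over that piece. The extension of that
piece to the real closure of $\R(a_1,\ldots,a_{6\ell+12})$, with the $a_l$
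ordered as successive infinitesimals, contains the point
$(a_1,\ldots,a_{6\ell+12})$. So we obtain triangulations of the $27$ fibers
by running the algorithm of Theorem~\ref{thm:bpr}(iii) over the ordered
domain $\R[a_1,\ldots,a_{6\ell+12}]$. As the number of parameters is fixed,
an operation in this domain has cost polynomial in the degrees. The total
cost is $(sd)^{\Oh(c)}$, where
$$
  c=\big(n\log^{3\ell+4}n\big)\big(n_1\log^{3\ell+4}n_1\big)
    \big(n_2\log^{3\ell+4}n_2\big)\,2^{\Oh(n_3)}
   \le n(\log n)^{4\ell+5+o(1)}.
$$

The homology of the triangulations is computed in polynomial time through
Smith normal forms~\cite{KB}. We then go back through the three rounds,
solving~\eqref{eq:reduce} for $H_j(S_z)$ for $j=0,1,\ldots,\ell$ in turn.
No factoring is needed for this. In polynomial time one writes the known
torsion coefficients as products of powers of pairwise coprime integers
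$b>1$, see~\cite{BDS}. Each known group is then a sum of copies of $\Z$ and
of groups $\Z/b^e$. The multiplicities are invariants of the group, as one
sees by localizing at a prime factor of $b$, and it suffices to subtract
them. This settles the degrees $j\le\ell$.

For the top degrees, embed $\R^n$ in $\IS^n$ by stereographic projection.
The set $\IS^n\setminus S\subset\R^{n+1}$ is defined by $s+2$ polynomials
of degree at most $2d$. Consider a triangulation of $\IS^n$ compatible with
$S$. The sets $S$ and $\IS^n\setminus S$ deformation retract onto
complementary full subcomplexes of its barycentric subdivision. So
Alexander duality gives
$\widetilde H_j(S)\cong\widetilde H^{n-1-j}(\IS^n\setminus S)$. For
$j\ge n-\ell$ the last group is determined by the homology of
$\IS^n\setminus S$ up to degree $\ell$. This proves~(i).

The set $\cM_\IS$ is the zero set of one polynomial of degree at most $2D$
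in $\R^{n+1}$, so~(i) applies to it. For $\cM_\IP$ consider the set of
matrices
$$
    \{xy^{\rm t}\mid x\in\cM_\IS,\ y\in\IS^{\ell+1}\}
    \subset\R^{(n+1)\times(\ell+2)}.
$$
It consists of the matrices of Frobenius norm one whose $2\times2$ minors
vanish and whose columns are zeros of $f$. So it is also the zero set of
one polynomial of degree at most $2D$, in $\Oh(n)$ variables. It is a fiber
bundle over $\cM_\IP$ with fiber $\IS^{\ell+1}$, and therefore it has the
homology of $\cM_\IP$ up to degree $\ell$. This proves~(ii).
\end{proof}

\section{Deferred proofs}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:leray}}\label{sec:leray}

For a closed set $C\subset K$ the Leray spectral sequence
$$
    E_2^{a,b}=H^a(\R^r;\mathcal R^b_C)\ \Longrightarrow\ H^{a+b}(K,C;F)
$$
is natural in $C$. The stalk of the sheaf $\mathcal R^b_C$ at $w$ is
$H^b(K_w,C_w;F)$. Since $F$ is nonnegative, the sequence lies in the first
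quadrant. So $H^c(K,C;F)$ has a filtration
$L^0\supset L^1\supset\cdots\supset L^{c+1}=0$, in which $L^0$ is the whole
group and $L^a/L^{a+1}$ is a subquotient of $E_2^{a,c-a}$. The subgroup
$L^1$ consists of the classes that vanish on all fibers.

By hypothesis the map $\mathcal R^j_{C_j}\to\mathcal R^j_{C_{j-1}}$ is
zero. Hence the map $H^c(K,C_j)\to H^c(K,C_{j-1})$ sends $L^{c-j}$ into
$L^{c-j+1}$. Using this for $j=i-1,\ldots,0$ in turn, we see that the
subgroup $L^{c-i+1}$ of $H^c(K,C_{i-1})$ maps to zero in $H^c(K,C_{-1})$.
The case $c=i-1$ is~(i) and the case $c=i$ is~(ii).\qed

\subsection{Proof of Lemma~\ref{lem:glue}}\label{sec:glue}

Choose injective resolutions $F\to\cE$ on $V$ and $\psi^*\cE\to\cE'$ on
$I$. Call their sections cochains, and say that a cochain vanishes on a set
if all its germs there are zero. These sheaves and their restrictions to
closed sets are soft. So cochains extend from closed subsets, and
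cohomology relative to a closed set is computed by the cochains vanishing
on it. The cone $G$ is represented by a complex of flabby sheaves whose
sections of degree $j$ are the pairs $(a,c)$, with $a$ a cochain of degree
$j+1$ on $V$ and $c$ a cochain of degree $j$ on $I$. Its differential is
$$
       d(a,c)=(da,\ \psi^*a-dc).
$$
By properness, $(a,c)$ vanishes on $\Gamma$ if and only if $a$ vanishes on
$V_\Gamma$ and $c$ vanishes on $I_\Gamma$. The same holds for $\Gamma_0$.

Represent $\alpha$ by a cocycle $a$ vanishing on $C$. By~(c), its
restriction to $V_\Gamma$ is $db$ for some $b$ vanishing on $C$. Extend $b$
to $V$ and replace $a$ by $a-db$. Now $a$ vanishes on $V_\Gamma$, and it
still represents $\alpha$.

By~(d), $\psi^*a=dc$ for some $c$ vanishing on $D$. The restriction of $c$
to $I_\Gamma$ is a cocycle of degree $i-1$ vanishing on $D$. By~(b) it
equals $db'$ for some cochain $b'$ on $I_\Gamma$. Extend $b'$ to $I$ and
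replace $c$ by $c-db'$. Now $c$ vanishes on $I_\Gamma$, and still
$\psi^*a=dc$.

Thus $(a,c)$ is a cocycle of $G$ of degree $i-1$ vanishing on $\Gamma$.
By~(a) it equals $d(a',c')$ for some $(a',c')$ vanishing on $\Gamma_0$. In
particular $a=da'$, and $a'$ vanishes on $V_{\Gamma_0}\supset A$.\qed

\subsection{Proof of Proposition~\ref{prop:morse}}\label{sec:morse}

Let $\Sigma_z\subset\R^k\times\R^k$ be the set of pairs $(\phi,\pi y)$ such
that~\eqref{eq:crit} holds for some $B\in\cB$ and some real $t$ and $y$. It
is semialgebraic, and it depends semialgebraically on $z$. Write
$\Sigma_{z,\phi}$ for its fiber over $\phi$. In this subsection closures
are Euclidean.

The following lemma is an explicit instance of the microlocal Morse theory
of Kashiwara and Schapira~\cite[Ch.~V]{KS}. The perturbation by a sum of
high powers in its proof is the usual one of the critical point
method~\cite{BPR}.

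\begin{lemma}\label{lem:morse}
Let $F$ be nonnegative and generated by $\cB_z$, let $\alpha$ be a nonzero
section of $\cH^0F$, and let $\phi\ne0$. If $x_0$ minimizes
$\langle\phi,\cdot\rangle$ on the support of $\alpha$, then
$(\phi,x_0)\in\overline{\Sigma_z}$.
\end{lemma}

\begin{proof}
Suppose not. There is then a number $0<r<\|\phi\|$ such that $\Sigma_z$
contains no pair $(\phi',x)$ with $\|\phi'-\phi\|<r$ and $\|x-x_0\|<r$.
Choose a smooth function $\chi\ge0$ with compact support in the open ball
of radius $r$ around $x_0$, such that $\chi(x_0)>0$ and
$\|\nabla\chi\|<r$. For $\lambda\in[0,1]$ put
$$
   h_\lambda(x):=\langle\phi,x-x_0\rangle+\chi(x_0)-\lambda\chi(x),\qquad
   K_\lambda:=\{x\mid h_\lambda(x)\le0\}.
$$
The sets $K_\lambda$ increase with $\lambda$. The set $K_0$ misses the
support of $\alpha$, while $K_1$ contains $x_0$. So the restriction
$H^0(K_1;F)\to H^0(K_0;F)$ is not injective. We reach a contradiction by
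showing that $H^*(K_1;F)\to H^*(K_0;F)$ is an isomorphism. By the five
lemma it suffices to treat the generators of $F$. Thus we fix $B\in\cB$ and
show that the inclusion
\begin{equation}\label{eq:incl}
     B_z\cap\pi^{-1}K_0\subset B_z\cap\pi^{-1}K_1
\end{equation}
induces an isomorphism in cohomology.

Let $O$ be a bounded open neighborhood of $B_z$. Choose $\e>0$ so small
that no point of $\partial O$ satisfies all the inequalities $g_j\ge-\e$.
Then choose $\nu>0$ so small that
$$
    \Psi(y):=\prod_j\big(g_j(z,y)+\e\big)
              -\nu\Big(1+\sum_ly_l^{2\delta+2}\Big)
$$
is positive on $B_z$. Let $Y$ be the set of $y\in\overline O$ with
$\Psi\ge0$ and $g_j\ge-\e$ for all $j$. It is a compact neighborhood of
$B_z$ contained in $O$. The product in $\Psi$ is positive on $Y$, so all
the inequalities $g_j\ge-\e$ are strict there. Hence $Y$ is open and closed
in the compact set $\{\Psi\ge0\}$.

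Suppose that $\|\pi y-x_0\|<r$. The gradient of $h_\lambda\circ\pi$ at $y$
is $\pi^{\rm t}\phi'$, where $\phi':=\phi-\lambda\nabla\chi(\pi y)$, and it
is nonzero. If $\nabla\Psi(y)=\mu\,\pi^{\rm t}\phi'$ for some $\mu\in\R$,
then $y$ solves~\eqref{eq:crit} for the direction $\phi'$, with
$$
    t_1=\e,\qquad t_2=\frac1{(2\delta+2)\nu},\qquad t_3=-\mu t_2.
$$
The choice of $r$ excludes this. So the two gradients are linearly
independent. Let $\xi_\lambda(y)$ be the vector in their span with
$$
   \langle\nabla\Psi(y),\xi_\lambda(y)\rangle=0,\qquad
   \langle\pi^{\rm t}\phi',\xi_\lambda(y)\rangle=\chi(\pi y).
$$
Setting $\xi_\lambda(y):=0$ for $\|\pi y-x_0\|\ge r$, we get a smooth vector
field depending on the time $\lambda$. Both $\Psi(y)$ and
$h_\lambda(\pi y)$ are constant along its trajectories. Its flow therefore
exists on $Y$ for $\lambda\in[0,1]$, and it maps $Y\cap\pi^{-1}K_0$
homeomorphically onto $Y\cap\pi^{-1}K_\lambda$. It follows that the
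inclusion of $Y\cap\pi^{-1}K_0$ in $Y\cap\pi^{-1}K_1$ is homotopic to a
homeomorphism. The sets $Y$ form a basis of compact neighborhoods of $B_z$.
By continuity of cohomology, \eqref{eq:incl} induces an isomorphism.
\end{proof}

It remains to exchange the closure with the choice of a direction. We use a
dimension count of the kind introduced by Heintz and Schnorr~\cite{HS}.

\begin{proof}[Proof of Proposition~\ref{prop:morse}]
Call $\phi$ {\em good for $z$} if $\phi\ne0$ and the fiber of
$\overline{\Sigma_z}$ over $\phi$ equals $\overline{\Sigma_{z,\phi}}$. This
is a semialgebraic condition on $(z,\phi)$. For fixed $z$, Hardt's
theorem~\cite{Hardt} gives a finite semialgebraic partition of the space of
directions over whose pieces the pair $(\R^k\times\R^k,\Sigma_z)$ is
trivial. Every nonzero $\phi$ in the interior of a piece is good. So the
directions that are not good for $z$ form a set of dimension at most $k-1$.

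Consider the tuples $(\phi_0,\ldots,\phi_p)$ for which there is some $z$
such that no $\phi_a$ is good for $z$. They form a semialgebraic set of
dimension at most
$$
      p+(p+1)(k-1)<(p+1)k.
$$
With probability one, therefore, every $z\in\R^p$ has a good direction
$\phi_a$. Let $\alpha$ be a nonzero section of $\cH^0F$. Its support is
compact, so $\langle\phi_a,\cdot\rangle$ attains its minimum there at some
point $x_0$. By Lemma~\ref{lem:morse},
$x_0\in\overline{\Sigma_{z,\phi_a}}\subset E_z$.
\end{proof}

\section{On the bit cost}\label{sec:bit}

We finish by replacing the random real numbers with random integers.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Fix an input with integer coefficients, and let $T\ge n$ be the bound for
the cost in part~(i). We stop the algorithm after $T$ steps, so that it
uses a vector $\omega\in\R^T$ of random numbers. Each random choice in our
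proofs only has to avoid a set of Lebesgue measure zero, and the
restriction to $[0,1]$ was never used. So the output is correct for almost
all $\omega\in\R^T$.

As a function of $\omega$, the algorithm is an algebraic computation tree
of depth at most $T$. Its output is determined by the path followed. There
are at most $3^T$ tests in the tree. After numerators and denominators are
separated, they are sign tests on polynomials in $\omega$ of degree
$2^{\Oh(T)}$. Let $\Pi$ be the product of those that are not identically
zero, so that $\deg\Pi\le2^{\Oh(T)}$. If $\Pi(\omega)\ne0$, the path is
constant on a neighborhood of $\omega$, and hence the output at $\omega$ is
correct. Now draw the coordinates of $\omega$ uniformly from
$\{1,\ldots,2^{cT}\}$, for a large enough constant $c$. By the
Schwartz--Zippel lemma~\cite{Schwartz}, $\Pi(\omega)=0$ with probability at
most $2^{-T}\le2^{-n}$.

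All the data are now integers of $L+\Oh(T)$ bits. In $\Det$, each
polynomial is obtained through $\Oh(\log n)$ nested steps. A step forms a
critical tower, a sum of squares or a linear substitution. In the first
round each step multiplies the bit length by $(nsd)^{\Oh(1)}$, so the whole
call multiplies it by $T^{\Oh(1)}$. The same argument, with the
corresponding values of $n$, $s$ and $d$, applies to the other two rounds.
The remaining computations consist of a fixed number of successive stages
covered by Theorem~\ref{thm:bpr}, followed by polynomial time computations
with integers. So all the integers that occur have $LT^{\Oh(1)}$ bits, and
the running time is $(LT)^{\Oh(1)}$.
\end{proof}

\end{document}
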